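\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\bC}{\mathcal{C}}
\newcommand{\bE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\conv}{^{\smallsmile}}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\VCSP}{VCSP}
\DeclareMathOperator{\MinCSP}{MinCSP}
\DeclareMathOperator{\CSP}{CSP}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title{A complexity dichotomy for finite-valued constraints\\ over all $\omega$-categorical templates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a network of constraints is inconsistent, one may ask for an assignment that violates as few of them as possible. We classify the complexity of this task for every $\omega$-categorical constraint language and, more generally, for every finite-valued language with an oligomorphic automorphism group. Either a linear program computes the optimum, or the language pp-constructs $K_3$ and the problem is NP-hard. This extends the finite-domain dichotomy of Thapper and \v{Z}ivn\'y. It also proves the finite-valued case of a conjecture of Bodirsky, Semani\v{s}inov\'a and Lutz, without the hypotheses of homogeneity and finite boundedness. The proof transfers the problem to finite sets along a family of coordinate maps. As applications, we list the maximally tractable sets of binary relations of the Interval and Block Algebras, and obtain a dichotomy for the resilience of homomorphism-closed queries in monadic second-order logic.
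\end{abstract}

\section{Introduction}

Qualitative calculi such as the Interval Algebra \cite{Allen} describe time and space by relations over an infinite domain. Finding the fragments of a calculus for which consistency is tractable is a long-running programme \cite{Hirsch}. Information gathered from several sources is often inconsistent, however, and then one wants to retain as much of it as possible. The task of minimising the number of violated constraints is called \emph{MinCSP}. Over $(\Q;<)$ it is the feedback arc set problem, and over an infinite set with $=$ and $\neq$ it is correlation clustering. We ask for which languages it can be solved in polynomial time.

A natural setting for the question is the \emph{valued constraint satisfaction problem} (VCSP), in which one minimises a sum of cost functions drawn from a fixed language. The language is \emph{finite-valued} if no cost is infinite, as is the case for MinCSP. Over a finite domain, every finite-valued VCSP is either solved by linear programming or NP-hard \cite{TZ}. There is also a finite-domain dichotomy when infinite costs are allowed, which rests on the dichotomy for ordinary CSPs \cite{KKR,Bulatov,Zhuk}.

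Many qualitative calculi have $\omega$-categorical templates, that is, templates with an oligomorphic automorphism group. The study of VCSPs under this assumption was begun in \cite{BSL}. Conjecture~9.3 of that paper concerns languages whose automorphism group is that of a reduct of a finitely bounded homogeneous structure, and predicts that the VCSP is in P unless the language pp-constructs $K_3$. The conjecture has been proved for languages definable in $(\Q;<)$ by \cite{BBS}, who pose the random graph as the next case. Dichotomies are also known for languages that come from certain classes of database queries \cite{BSL,BS}, and the parameterised complexity of MinCSP is known for sets of basic interval relations \cite{Dabrowski}. For ordinary CSPs, $\omega$-categoricity alone does not yield a dichotomy \cite{BG,BBHS}, and there are hard $\omega$-categorical CSPs that do not pp-construct $K_3$ \cite{Gillibert}.

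Our proof bears some resemblance to the method of \emph{classification transfer} from \cite{BJMM}, developed further in \cite{BJMMS}. There an object is observed through several different coordinate maps, for instance an interval through its two endpoints. A classification can be carried across provided that the observations can be put together again by a primitive positive formula. We observe an optimal solution through one coordinate map for each small set of variables, and each of these maps has finitely many values. We isolate a condition, the \emph{Helly property}, under which all compatible observations can be put together again. When it fails, three coordinate maps witness the failure, and a primitive positive formula that combines the three yields hardness.

The outcome is Theorem~\ref{thm:main}: \emph{every finite-valued VCSP with an oligomorphic automorphism group is solved by linear programming or is NP-hard}, and in the hard case the language pp-constructs $K_3$. This settles the finite-valued case of the conjecture of \cite{BSL}, for a larger class of groups than was conjectured. In particular, MinCSP has a dichotomy over all $\omega$-categorical structures, although CSP has none. No homogeneity, finite boundedness or Ramsey property is assumed, and the finite-domain dichotomy of \cite{TZ} is not used as a black box.

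Section~\ref{sec:prelim} introduces the finite sets that serve as coordinates and states the results that we quote. Section~\ref{sec:transfer} proves the transfer and the dichotomy. Section~\ref{sec:apps} applies them to the Interval and Block Algebras and to database queries.

\section{Preliminaries}
\label{sec:prelim}

A \emph{finite-valued language} $\Gamma$ consists of a non-empty, finite or countable domain $B$ and finitely many \emph{cost functions} $f\colon B^k\to\Q$, with $k\geq 1$. An automorphism of $\Gamma$ is a permutation of $B$ that preserves every cost function. A language, or a relational structure, is \emph{oligomorphic} if its automorphism group has finitely many orbits of $n$-tuples for every $n$. For countable relational structures this is the same as being $\omega$-categorical. From now on, $\Gamma$ is an oligomorphic finite-valued language. The problem $\VCSP(\Gamma)$ is the following.

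\medskip
\noindent\emph{Instance:} A rational $u$, a finite set $V$ of variables, and a sum $I$ of \emph{constraints} $w\cdot f(v_1,\dots,v_k)$. Here $f$ is a cost function of $\Gamma$, the weight $w\geq0$ is rational, and the $v_i\in V$ need not be distinct.

\noindent\emph{Question:} Is $\opt(I):=\min_{s\in B^V}I(s)$ at most $u$?
\medskip

The minimum exists because $I$ is constant on orbits. The \emph{scope} of a constraint is the set of its variables. For a relational structure $\bB$ with finite signature, $\MinCSP(\bB)$ is the VCSP in which each relation costs $0$ where it holds and $1$ elsewhere. Our algorithm allows weights written in binary. Our hardness results need only unit weights, with repetition of constraints allowed.

\subsection{Faces and Atoms}

Let $S$ be a finite set. A function $\phi\colon B^S\to\Q$ is \emph{expressible} if there are a rational $c$ and an instance $I$ on a set $V\supseteq S$ such that
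\[ \phi(s)=c+\min\{I(t) : t\in B^V,\ t|_S=s\}. \]
An expressible function is constant on orbits, so it has finitely many values. Expressible functions are closed under non-negative rational combinations, renaming variables, adding dummy variables, and minimising over variables.

A \emph{face} on $S$ is the set of minimisers of an expressible function on $B^S$. Faces are thus non-empty. Every face $R$ is \emph{exposed} by some expressible $\phi$, meaning that $\phi\geq0$ and $R$ is the zero set of $\phi$. An \emph{atom} is a face that is minimal under inclusion. We write $\At(R)$ for the set of atoms contained in a face $R$, and $\At_S$ for the set of all atoms on $S$. For $T\subseteq S$, the projection of $R$ to $T$ is $R|_T$. To \emph{impose} a face $Q\subseteq B^T$ on $R$ is to pass to $\{s\in R: s|_T\in Q\}$.

For example, take $\MinCSP(\Q;<)$. Breaking ties never raises the cost, so every face contains an injective tuple. It follows that the atoms on $S$ correspond to the strict linear orders of $S$.

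\begin{lemma}
\label{lem:basic}
Let $R$ be a face on $S$, let $\psi$ be expressible on $B^S$, and let $T\subseteq S$.
\begin{enumerate}
\item[(a)] The sets $B^S$ and $R|_T$ are faces, and so is the set of minimisers of $\psi$ within $R$. Imposing a face on $R$ gives a face or the empty set.
\item[(b)] The set $\At(R)$ is finite and non-empty. An atom that meets $R$ is contained in $R$. The function $\psi$ is constant on each atom, and its minimum over $R$ is attained on an atom.
\item[(c)] The atoms of $R|_T$ are exactly the projections of the atoms of $R$.
\item[(d)] Some expressible function on $B^T$ takes, on each $a\in\At(R|_T)$, the value $\min\{\psi(\alpha):\alpha\in\At(R),\ \alpha|_T=a\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi$ expose $R$. Choose $M$ so large that $M\phi+\psi$ is larger at every tuple outside $R$ than at any tuple in $R$.

For (a) use, in turn, the zero function, the minimum of $\phi$ over the variables in $S\setminus T$, the function $M\phi+\psi$, and a sum of two exposing functions.

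Faces are unions of orbits, so there are finitely many on $S$. The rest of (b) follows from (a) and the minimality of atoms.

For (c), let $\alpha$ be an atom and let $a$ be an atom of $\alpha|_T$. Imposing $a$ on $\alpha$ gives a face, which must be $\alpha$, so $\alpha|_T=a$. Conversely, if $a\in\At(R|_T)$, then imposing $a$ on $R$ gives a face $R_a$, and each of its atoms projects onto $a$.

For (d), minimise $M\phi+\psi$ over the variables in $S\setminus T$. The result is constant on $a$, so its value there is the minimum of $\psi$ over $R_a$. Now apply (b).
\end{proof}

We use (a)--(c) without further comment. An \emph{edge} is a face with exactly two atoms. Any two rationals are the values of an expressible function on these two atoms: take a multiple of a function exposing one of them, and add a constant. The next lemma is modelled on the polytope argument by which \cite{TZ} connect the elements of a finite core. It depends on the costs being finite.

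\begin{lemma}
\label{lem:edges}
If the atoms of a face $R$ are split into non-empty parts $X$ and $Y$, then some edge contained in $R$ has an atom in each part. Hence any two atoms of $R$ are joined by a path of edges contained in $R$.
\end{lemma}
\begin{proof}
Among the faces contained in $R$ that have atoms in both parts, take one with the fewest atoms. We may assume that it is $R$. Let $\alpha\in X$ and $\beta\in Y$ be exposed by $\phi_\alpha$ and $\phi_\beta$. Let $t\in[0,1]$ be largest such that an atom from $X$ minimises $(1-t)\phi_\alpha+t\phi_\beta$ on $\At(R)$. Then $t$ is rational and $0<t<1$. By continuity, an atom from $Y$ is also a minimiser for this $t$. By the choice of $R$, the function is therefore constant on $\At(R)$.

Since $\alpha$ is the only minimiser of $\phi_\alpha$, it is the only maximiser of $\phi_\beta$ on $\At(R)$. This holds for every $\alpha\in X$, so $|X|=1$. Symmetrically, $|Y|=1$.
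\end{proof}

\subsection{Interpretations}

A formula is \emph{primitive positive} (pp) if it is built from atomic formulas, including equalities, by conjunction and existential quantification. A \emph{pp-interpretation} of a relational structure $\bC$ in $\bA$ is a partial surjection $A^d\to C$, its \emph{coordinate map}, under which the domain, equality and the relations of $\bC$ have pp-definable preimages. A \emph{pp-power} of $\bA$ is a structure on some $A^d$ whose relations are pp-definable when read as relations on $A$. We say that $\bA$ \emph{pp-constructs} $\bC$ if $\bC$ is homomorphically equivalent to a pp-power of $\bA$. We say that $\Gamma$ pp-constructs $\bC$ if some structure on $B$ whose relations are finitely many faces does so. This implies pp-constructibility in the sense of \cite{BSL}.

Every oligomorphic relational structure is homomorphically equivalent to a \emph{model-complete core}, which is an oligomorphic structure in which every orbit of tuples is pp-definable \cite{Cores,Book}. For oligomorphic structures, pp-constructibility is transitive, and it includes both pp-interpretation and the expansion of a model-complete core by finitely many parameters \cite{BOP}.

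A digraph is \emph{smooth} if every vertex has an in-neighbour and an out-neighbour. Its quotient by a group of automorphisms has the orbits as vertices, with an arc wherever there is an arc between representatives.

\begin{lemma}[{Theorem 3 in \cite{BBKMP}}]
\label{lem:loop}
Let $\bA$ be a smooth digraph, and let $G$ be a group of automorphisms of $\bA$ with finitely many orbits of pairs. If the quotient $\bA/G$ is symmetric, loopless and not bipartite, then $\bA$ expanded by the orbits of $G$ pp-interprets every finite structure with parameters.
\end{lemma}

\section{Classification Transfer}
\label{sec:transfer}

Every instance has an optimal solution $s$ that lies in an atom. For each set $T$ of variables we record the atom that contains $s|_T$. These are our coordinate maps. Their kernels need not be pp-definable, so we cannot apply the transfer results of \cite{BJMM,BJMMS} to them, and we prove directly what we need.

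A \emph{condition} on $V$ is a pair $(T,a)$ with $T\subseteq V$ and $a\in\At_T$. A tuple $s\in B^V$ \emph{satisfies} it if $s|_T\in a$. Two conditions $(T,a)$ and $(T',a')$ are \emph{compatible} if $a|_{T\cap T'}=a'|_{T\cap T'}$. We say that $\Gamma$ has the \emph{Helly property} if the following holds for every finite $V$, every face $R$ on $V$ and any three conditions on $V$:
\begin{quote}
if each two of the conditions are satisfied by some tuple of $R$, then all three are satisfied by some tuple of $R$.
\end{quote}
This is an analogue of the decomposability of relations with a majority polymorphism \cite{BP}. It fails for $\MinCSP(\Q;<)$, as the conditions $x<y$, $y<z$ and $z<x$ show. The next lemma is loosely analogous to pp-homotopy in \cite{BJMM}.

\begin{lemma}
\label{lem:glue}
If $\Gamma$ has the Helly property, then every finite family of pairwise compatible conditions on $V$ is satisfied by an atom on $V$.
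\end{lemma}
\begin{proof}
We claim that $n\geq2$ conditions which are pairwise satisfiable in a face $R$ are jointly satisfiable in $R$. For $n>2$, impose the last condition on $R$. By the Helly property, the others are pairwise satisfiable in the resulting face, and induction applies.

Two compatible conditions are satisfiable in $B^V$, because any tuple of $a$ agrees on $T\cap T'$ with some tuple of $a'$. By the claim, the tuples satisfying the whole family form a face. Take one of its atoms.
\end{proof}

Write an instance as $I=\sum_\ell\phi_\ell$, where the constraint $\phi_\ell$ is viewed as an expressible function on its scope $S_\ell$. We assume that every variable occurs in some scope. Let $\cS$ be the family of non-empty subsets of scopes. A family of atoms $a_S\in\At_S$, for $S\in\cS$, is \emph{coherent} if $a_S|_T=a_T$ whenever $T\subseteq S$.

\begin{corollary}
\label{cor:transfer}
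If $\Gamma$ has the Helly property, then $\opt(I)$ is the minimum of $\sum_\ell\phi_\ell(a_{S_\ell})$ over all coherent families.
\end{corollary}
\begin{proof}
An optimal atom on $V$ projects to a coherent family. By Lemma~\ref{lem:glue}, every coherent family comes from an atom on $V$.
\end{proof}

This moves the problem to finite domains, much as orbits are used in \cite{BM,BSL}. Let $\LP(I)$ be the optimum of the following relaxation. Its unknowns are probability distributions $\mu_S$ on $\At_S$, for $S\in\cS$. It requires that $\mu_S$ projects to $\mu_T$ whenever $T\subseteq S$, and it minimises
\[ \sum_\ell\ \sum_{a\in\At_{S_\ell}}\mu_{S_\ell}(a)\,\phi_\ell(a). \]
Scopes have bounded size. The relevant atoms, their projections and their costs therefore form finite tables that depend only on $\Gamma$. Hence $\LP(I)$ can be computed in polynomial time.

\begin{theorem}
\label{thm:main}
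Let $\Gamma$ be an oligomorphic finite-valued language.
\begin{enumerate}
\item If $\Gamma$ has the Helly property, then $\LP(I)=\opt(I)$ for every instance $I$, and $\VCSP(\Gamma)$ is in P.
\item Otherwise, $\Gamma$ pp-constructs $K_3$ and $\VCSP(\Gamma)$ is NP-hard. Moreover, for some $\varepsilon>0$ it is NP-hard to approximate the optimum of an instance with $n$ unit-weight constraints within additive error $\varepsilon n$.
\end{enumerate}
\end{theorem}

If $\Gamma$ is preserved by the automorphisms of a finitely bounded homogeneous structure, then $\VCSP(\Gamma)$ is in NP \cite{BSL}, so it is in P or NP-complete. We prove the second part of the theorem first.

\subsection{Hardness}

In this subsection, the indices of $\rho$, $T$, $a$ and $b$ are read modulo $3$.

\begin{lemma}
\label{lem:triangle}
Suppose that $\Gamma$ lacks the Helly property. Then there are a face $R$ on a set $V$ with exactly three atoms $\rho_0,\rho_1,\rho_2$, sets $T_0,T_1,T_2\subseteq V$, and atoms $a_i\neq b_i$ on $T_i$, such that
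\[ \rho_i|_{T_i}=b_i \qquad\text{and}\qquad \rho_j|_{T_i}=a_i \quad (j\neq i). \]
\end{lemma}
\begin{proof}
Let a face $R$ and conditions $(T_i,a_i)$ be a counterexample to the Helly property. For $i=1,2$, impose $a_i$ on $R$ and project to $T_0$. Let $D$ be the intersection of these two projections. It contains $a_0$, so it is a face. Call an atom of $D$ \emph{good} if it is satisfiable in $R$ together with both $a_1$ and $a_2$. The atom $a_0$ is not good. Some atom is good, because $a_1$ and $a_2$ are jointly satisfiable in $R$. By Lemma~\ref{lem:edges}, there is an edge $E\subseteq D$ with a good atom $b_0$ and an atom $a_0'$ that is not good.

Replace $a_0$ by $a_0'$, and impose $E$ on $R$. We still have a counterexample. Indeed, $a_0'$ is satisfiable with each of $a_1$ and $a_2$ since $a_0'\subseteq D$, the pair $a_1,a_2$ is satisfiable since $b_0$ is good, and the three are not jointly satisfiable. Repeat this step for the indices $1$ and $2$. Afterwards, every atom of $R$ projects to $a_i$ or $b_i$ on each $T_i$.

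Let $\chi_i$ be expressible on $B^{T_i}$ with $\chi_i(a_i)=0$ and $\chi_i(b_i)=1$. The values of $(\chi_0,\chi_1,\chi_2)$ on $\At(R)$ include $100$, $010$ and $001$, but not $000$. Minimising $\chi_0+\chi_1+\chi_2$ within $R$ gives a face whose atoms show exactly these three patterns. Replace $R$ by such a face with the fewest atoms.

Suppose that two atoms $\alpha\neq\alpha'$ of $R$ have the same pattern, and let $\psi$ expose $\alpha$. Let $m_i$ be the least value of $\psi$ on the atoms of $R$ with $\chi_i=1$. Since $a_i$ and $b_i$ are the atoms of an edge, $\psi-\sum_i m_i\chi_i$ agrees on $\At(R)$ with an expressible function. The minimisers of that function within $R$ still show all three patterns, but they exclude $\alpha'$. This contradicts the choice of $R$.
\end{proof}

We now combine the three coordinate maps $s\mapsto s|_{T_i}$ into one binary relation on $R$. Like the homotopy formulas of \cite{BJMM}, its definition has one conjunct for each map.

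\begin{lemma}
\label{lem:K3}
If $\Gamma$ lacks the Helly property, then $\Gamma$ pp-constructs $K_3$.
\end{lemma}
\begin{proof}
Take the data of Lemma~\ref{lem:triangle}. For $\{i,j,k\}=\Z_3$, put
\[ N_{i,j}=\{(s|_{T_i},s|_{T_j}):s\in R\},\qquad
X_{i,j}=\{(s|_{T_i},s|_{T_j}):s\in R,\ s|_{T_k}\in a_k\}. \]
Composing from left to right, put
\[ H_i=N_{i,i+1}\circ X_{i+1,i+2}\circ N_{i+2,i+1}\circ X_{i+1,i+2}\circ X_{i+2,i}. \]
For $x,y\in R$, write $x\to y$ if $(x|_{T_i},y|_{T_i})\in H_i$ for all three $i$. The structure $\bE=(R;\to,\rho_0,\rho_1,\rho_2)$ is oligomorphic and has a pp-interpretation in finitely many faces. We establish three facts about it.

\smallskip
\emph{(i) Every non-empty subset of $R$ that is pp-definable in $\bE$ is a face.}
Unfold the definitions in a pp-formula over $\bE$. We obtain a number of copies of $V$, each constrained by a face contained in $R$, with some variables identified. Only copies of the same element of $V$ are ever identified, so each copy of $V$ remains a set of distinct variables. Hence the solutions of the unfolded formula, if there are any, form a face. So does their projection to any one copy.

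\smallskip
\emph{(ii) There is no arc inside any $\rho_i$.}
Otherwise, unfold $\rho_i(x)\wedge\rho_i(y)\wedge x\to y$ and choose a solution that lies in an atom. Then every copy of $V$ takes a value in $\rho_0\cup\rho_1\cup\rho_2$. With such witnesses, $N_{j,k}$ leads from $b_j$ to $a_k$, while $X_{j,k}$ leads from $a_j$ to $b_k$ and from $b_j$ to $a_k$. The five steps of $H_i$ therefore pass through $b_i,a_{i+1},b_{i+2},a_{i+1},b_{i+2},a_i$. This gives $y|_{T_i}\in a_i$, which contradicts $y\in\rho_i$.

\smallskip
\emph{(iii) There is an arc from $\rho_i$ to $\rho_j$ whenever $i\neq j$.}
Both $\rho_n$ and $\rho_{n+1}$ project onto $a_{n+2}$. So we can choose tuples $s_n\in\rho_n$, for $n\in\Z$, such that $s_n$ and $s_{n+1}$ agree on $T_{n+2}$. Put
\[ u_{2n}=s_n|_{T_n},\qquad u_{2n+1}=s_n|_{T_{n+2}}=s_{n+1}|_{T_{n+2}}. \]
Then $u_m$ is a tuple on $T_{-m}$, and it lies in $a_{-m}$ if $m$ is odd. The three projections of $s_n$ are $u_{2n-1}$, $u_{2n}$ and $u_{2n+1}$. It follows that the appropriate relations $X$ and $N$ contain $(u_m,u_{m\pm1})$ for all $m$, and that the appropriate $N$ contains $(u_m,u_{m\pm2})$ for odd $m$. The following sequences of indices thus witness pairs of $H_{-m}$:
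\[
\begin{array}{ll}
m,\ m-1,\ m-2,\ m-1,\ m-2,\ m-3 & \text{for all } m,\\
m,\ m+2,\ m+1,\ m+2,\ m+1,\ m & \text{for odd } m,\\
m,\ m-1,\ m-2,\ m-4,\ m-5,\ m-6 & \text{for odd } m.
\end{array}
\]
Lowering the indices $2n-1,2n,2n+1$ by $0,3,3$ gives those of $s_{n-1}$. Lowering them by $3,3,6$ gives those of $s_{n-2}$. Hence $s_n\to s_{n-1}$ and $s_n\to s_{n-2}$, which proves (iii).

\smallskip
Let $\bC$ be the model-complete core of $\bE$, with homomorphisms $g\colon\bC\to\bE$ and $h\colon\bE\to\bC$. The unary relations $\rho_j^{\bC}$ are pairwise disjoint because of $g$, and non-empty because of $h$. Let $O$ be an orbit of elements of $\bC$, defined by a pp-formula $\theta$. In $\bE$, the formula $\theta$ defines a set containing $g(O)$. By (i), this set contains some $\rho_j$. Then $O\supseteq h(\rho_j)$, and so $O\subseteq\rho_j^{\bC}$. Different orbits cannot contain the same set $h(\rho_j)$. Therefore the orbits of $\bC$ are exactly the three sets $\rho_j^{\bC}$.

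By (ii) and (iii), the quotient of $(C;\to)$ by the automorphism group of $\bC$ is $K_3$. In particular, $(C;\to)$ is smooth. By Lemma~\ref{lem:loop}, $\bC$ pp-interprets $K_3$ with parameters. Hence $\Gamma$ pp-constructs $K_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
By Lemma~\ref{lem:K3}, some pp-formula $\eta$ over faces defines a digraph on a set $B^d$ that is homomorphically equivalent to $K_3$. Given a graph with $m$ edges, introduce $d$ variables for each vertex and a copy of $\eta$ for each edge. Identify variables as the equalities demand, and replace each face by an instance whose minimisers project onto it. After scaling, we have $O(m)$ unit-weight constraints.

Let $c$ be the sum of the separate optima of the instances used in one copy of $\eta$. There is a fixed $\delta>0$ such that, under any assignment, each copy costs either exactly $c$, in which case $\eta$ holds, or at least $c+\delta$. If the graph is $3$-colourable, the optimum is $cm$. Conversely, an assignment of cost $cm+\delta k$ shows that deleting at most $k$ edges makes the graph $3$-colourable. For some $\gamma>0$, it is NP-hard to distinguish $3$-colourable graphs from those that need $\gamma m$ deletions \cite{Petrank}. Both hardness claims follow.
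\end{proof}

\subsection{Tractability}

Throughout this subsection, $\Gamma$ has the Helly property, and $I$, $V$ and $\cS$ are as above. We turn a fractional solution of $I$ into a true solution of a much larger, symmetric instance. We then show that this instance has a symmetric optimum, which descends to $I$. The large instance occurs only in the analysis.

A \emph{sorted set} is a finite set $W$ in which every element has a \emph{sort} $v\in V$. A \emph{section} over $S\subseteq V$ is a map $\sigma\colon S\to W$ such that each $\sigma(v)$ has sort $v$. For an atom $\alpha$ on $W$, we write $\alpha_\sigma$ for the atom $\{s\circ\sigma:s\in\alpha\}$ on $S$. The images of two sections $\sigma$ and $\tau$ meet exactly in the image of $U=\{v:\sigma(v)=\tau(v)\}$. So the conditions $\alpha_\sigma=a$ and $\alpha_\tau=b$ are compatible if and only if $a|_U=b|_U$.

\begin{lemma}
\label{lem:least}
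Let $E$ be an edge on $S$ whose atoms $b_0,b_1$ have the same projection to every proper subset of $S$. Let $Z$ be a face on a sorted set $W$, and let $\tau_1,\dots,\tau_n$ be sections over $S$. Suppose that each $\alpha\in\At(Z)$ has a \emph{pattern} $z\in\{0,1\}^n$, meaning that $\alpha_{\tau_i}=b_{z_i}$ for all $i$. Then exactly one of the patterns that occur has the least number of ones.
\end{lemma}
\begin{proof}
The number of ones agrees on $\At(Z)$ with an expressible function. We may therefore pass to its minimisers and assume that all patterns have equally many ones. Suppose that two patterns occur. By Lemma~\ref{lem:edges}, some edge $Q\subseteq Z$ has atoms with different patterns. There are then sections $\tau,\tau'$ among the $\tau_i$ at which one atom of $Q$ reads $(0,1)$ and the other reads $(1,0)$. In particular, $\tau\neq\tau'$.

Let $\phi$ expose $Q$. For $p,q\in\{0,1\}$, let $h(p,q)$ be the least value of $\phi$ on the atoms $\alpha$ on $W$ with $\alpha_\tau=b_p$ and $\alpha_{\tau'}=b_q$. Such atoms exist, because the two conditions are compatible. We have $h(0,1)=h(1,0)=0$, while $h_0:=h(0,0)$ and $h_1:=h(1,1)$ are positive.

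Take copies $W_i$ of $W$, for $i\in\Z_3$. For each $v\in S$, identify $\tau'(v)$ in $W_i$ with $\tau(v)$ in $W_{i+1}$, and call the resulting element $\sigma_i(v)$. No two elements of one copy are identified, and $W_i\cap W_{i+1}=\sigma_i(S)$. Impose $E$ at each $\sigma_i$. Now minimise the sum of the three copies of $\phi$, plus $h_0$ for each $\sigma_i$ that carries $b_1$. By Lemma~\ref{lem:glue}, once the atoms at the $\sigma_i$ are fixed, the three copies can be optimised independently. If $b_1$ is carried $0$, $1$, $2$ or $3$ times, the least cost is, respectively,
\[ 3h_0,\qquad 2h_0,\qquad 2h_0+h_1,\qquad 3h_0+3h_1. \]
So in the face of minimisers, any two of the $\sigma_i$ can carry $b_0$, but all three cannot. This contradicts the Helly property.
\end{proof}

A \emph{symmetric cover} consists of a sorted set $W$, a finite group $G$ that acts on $W$ and preserves sorts, and a $G$-orbit $\cO_S$ of sections over $S$ for each $S\in\cS$. We require that $\sigma|_T\in\cO_T$ whenever $\sigma\in\cO_S$ and $\emptyset\neq T\subseteq S$. The next construction combines additive secret sharing with the usual link between linear programs and symmetric groups, as in \cite{KTZ}.

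\begin{lemma}
\label{lem:cover}
Let $(\mu_S)$ be a rational feasible solution of the linear program. There are a symmetric cover and an atom $\alpha$ on $W$ such that, for each $S\in\cS$ and uniformly random $\sigma\in\cO_S$, the atom $\alpha_\sigma$ has distribution $\mu_S$.
\end{lemma}
\begin{proof}
For a sufficiently large $q$, fix injections $e_T\colon\At_T\to\Z_q$, for $T\in\cS$. For $v\in V$, let $F_v$ be the set of maps from $\{T\in\cS:v\in T\}$ to $\Z_q$. Define a distribution $\nu_S$ on $\prod_{v\in S}F_v$ as follows. Draw $a$ from $\mu_S$, and then draw $x=(x_v)_{v\in S}$ uniformly subject to
\[ \sum_{v\in T}x_v(T)=e_T(a|_T)\qquad\text{for all non-empty }T\subseteq S. \]
Different equations have disjoint sets of unknowns. If an unknown of an equation is forgotten, the remaining ones are uniform and independent, whatever $a$ is. Since $\mu_S$ projects to $\mu_T$, it follows that $\nu_S$ projects to $\nu_T$ for $T\subseteq S$. Each $x$ in the support of $\nu_S$ determines the atom $a=a(x)$ from which it was drawn, and $a(x|_T)=a(x)|_T$.

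Let $m$ be a common denominator of all the probabilities $\nu_S(x)$. Let $W$ be the disjoint union of the sets $F_v^m$, where $F_v^m$ has sort $v$. Let $G$ be the symmetric group of degree $m$, permuting coordinates. A section over $S$ is the same as a sequence $(x^1,\dots,x^m)$ of elements of $\prod_{v\in S}F_v$. Let $\cO_S$ consist of the sequences in which each $x$ occurs exactly $m\nu_S(x)$ times. This defines a symmetric cover.

Prescribe the atom $a(x^1)$ at each section $(x^1,\dots,x^m)$ of each $\cO_S$. These conditions are pairwise compatible, so Lemma~\ref{lem:glue} supplies $\alpha$. For a uniformly random section in $\cO_S$, the entry $x^1$ has distribution $\nu_S$, and so $a(x^1)$ has distribution $\mu_S$.
\end{proof}

The proof of the last lemma shows that any asymmetry which cannot be removed by minimisation has no interaction with the rest of the instance. This plan is taken from \cite{TZ}, where it is carried out with fractional polymorphisms on a finite domain.

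\begin{lemma}
\label{lem:fixed}
Given a symmetric cover, every $G$-invariant expressible function $J$ on $B^W$ is minimised by an atom $\alpha$ such that $\sigma\mapsto\alpha_\sigma$ is constant on each $\cO_S$.
\end{lemma}
\begin{proof}
We treat the members of $\cS$ in order of non-decreasing size. Let $S$ be the next one. Suppose that atoms $a_T$ have been chosen for all earlier $T$, and that some minimiser of $J$ carries $a_T$ at every section in $\cO_T$, for all these $T$. Such minimisers form a $G$-invariant face $K$. We must choose $a_S$ so that the same is true with $S$ included.

\smallskip
\emph{Step 1: the sections of size $|S|$ can be set independently.}
Let $L\supseteq K$ be the face of all tuples on $W$ that satisfy the conditions $a_T$ on $\cO_T$ for $|T|<|S|$. Let $C$ be the union of the $\cO_T$ with $|T|=|S|$. For $\tau\in\cO_T\subseteq C$, let $D_\tau$ be the set of atoms on $T$ that project to $a_U$ for every non-empty $U\subsetneq T$. This is the set of atoms of a face, and it contains $\alpha_\tau$ for every $\alpha\in\At(L)$. For $y\in\prod_{\tau\in C}D_\tau$, put
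\[ \Psi(y)=\min\{J(\alpha):\alpha\in\At(L),\ \alpha_\tau=y_\tau\text{ for all }\tau\in C\}. \]
Two different sections in $C$ agree on fewer than $|S|$ variables. The conditions $y_\tau$ and those defining $L$ are therefore pairwise compatible, and $\Psi(y)$ is defined by Lemma~\ref{lem:glue}. The function $\Psi$ is invariant under the action of $G$ on $C$.

Let $R$ be a minimal $G$-invariant face contained in $K$. For every expressible $f$ on $B^S$,
\begin{equation}
\label{eq:const}
\sum_{\sigma\in\cO_S}f(\beta_\sigma)\ \text{ has the same value for all }\beta\in\At(R),
\end{equation}
because the minimisers of this sum within $R$ form a $G$-invariant face. Fix $\rho\in\At(R)$, and put $x=(\rho_\tau)_{\tau\in C}$ and $A=\{\rho_\sigma:\sigma\in\cO_S\}$. Then $\Psi(x)=\min J$, so $x$ minimises $\Psi$. We write $y[\sigma:=a]$ for $y$ with its entry at $\sigma$ replaced by $a$.

\smallskip
\emph{Step 2: for $\sigma_0\in\cO_S$ and all $y,y'$, the difference $\Psi(y[\sigma_0:=a])-\Psi(y'[\sigma_0:=a])$ is the same for all $a\in A$.}
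By Lemma~\ref{lem:edges}, we may assume that $y$ and $y'$ differ at a single section $\tau\neq\sigma_0$, and that $b_0=y_\tau$ and $b_1=y'_\tau$ are the atoms of an edge $E$. For $a\in D_{\sigma_0}$, put
\[ f_0(a)=\Psi(y[\sigma_0:=a]),\qquad f_1(a)=\Psi(y'[\sigma_0:=a])+\lambda, \]
where $\lambda$ is a rational constant. By Lemma~\ref{lem:basic}(d), both functions are restrictions of expressible functions. By \eqref{eq:const}, we can choose $\lambda$ and $c$ so that
\begin{equation}
\label{eq:balance}
\sum_{\sigma\in\cO_S}f_0(\beta_\sigma)=\sum_{\sigma\in\cO_S}f_1(\beta_\sigma)=c\qquad\text{for all }\beta\in\At(R).
\end{equation}

For each $\sigma\in\cO_S$, attach a fresh copy $W_\sigma$ of $W$ to $W$, by identifying the copy of $\sigma_0(v)$ with $\sigma(v)$ for all $v\in S$. The result is a sorted set. Let $\tau^\sigma$ be the copy of $\tau$ in $W_\sigma$. Impose $R$ on $W$. On each $W_\sigma$, impose $L$, impose the entries of $y$ at $C\setminus\{\sigma_0,\tau\}$, and impose $E$ at $\tau^\sigma$. Subject to this, minimise the sum of the copies of $J$ on the $W_\sigma$, plus $\lambda$ for each $\tau^\sigma$ that carries $b_1$. Let $Z$ be the face of minimisers.

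Fix an atom $\beta\in\At(R)$ on $W$ and a pattern $z\in\{0,1\}^{\cO_S}$ at the sections $\tau^\sigma$. The copies meet only inside $W$. By Lemma~\ref{lem:glue}, the least cost with these data is therefore
\[ \sum_{\sigma\in\cO_S}f_{z_\sigma}(\beta_\sigma). \]
Since $R$ is $G$-invariant, this formula shows that the set of patterns of atoms of $Z$ is $G$-invariant. The atoms $b_0,b_1\in D_\tau$ have the same proper projections, so Lemma~\ref{lem:least} applies. The unique pattern with the fewest ones is then fixed by $G$. As $\cO_S$ is an orbit, this pattern is constant. By \eqref{eq:balance}, the minimum cost is $c$. Taking $\beta=\rho$, we obtain
\[ \sum_{\sigma\in\cO_S}\min\{f_0(\rho_\sigma),f_1(\rho_\sigma)\}\ \geq\ c. \]
Together with \eqref{eq:balance}, this forces $f_0=f_1$ on $A$, which completes Step~2.

\smallskip
\emph{Step 3: symmetrisation.}
For $a,a'\in A$ and $\sigma\in\cO_S$, put
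\[ d(a,a')=\Psi(y[\sigma:=a])-\Psi(y[\sigma:=a']). \]
By Step~2 this does not depend on $y$, and by $G$-invariance it does not depend on $\sigma$. Take $y=x$ and choose $\sigma$ with $x_\sigma=a'$. Since $x$ minimises $\Psi$, we get $d(a,a')\geq0$. Exchanging $a$ and $a'$ gives $d(a,a')=0$.

Now choose any $a_S\in A$, and overwrite the entries of $x$ on $\cO_S$ by $a_S$, one at a time. The value of $\Psi$ remains $\min J$. An atom that attains the final value carries $a_S$ on all of $\cO_S$. It also respects the earlier choices: those with $|T|<|S|$ are part of $L$, and those with $|T|=|S|$ are entries of $x$ that we did not change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
Coherent families are feasible solutions of the linear program, so $\LP(I)\leq\opt(I)$. For the converse, apply Lemma~\ref{lem:cover} to a rational optimal solution, and define
\[ J(s)=\sum_\ell\frac1{|\cO_{S_\ell}|}\sum_{\sigma\in\cO_{S_\ell}}\phi_\ell(s\circ\sigma)\qquad(s\in B^W). \]
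This function is expressible and $G$-invariant, and it has value $\LP(I)$ on the atom given by that lemma. By Lemma~\ref{lem:fixed}, some minimiser of $J$ carries a single atom $a_S$ on each $\cO_S$. The family $(a_S)$ is coherent, because sections in $\cO_S$ restrict to sections in $\cO_T$. By Corollary~\ref{cor:transfer},
\[ \opt(I)\leq\sum_\ell\phi_\ell(a_{S_\ell})=\min J\leq\LP(I).\qedhere \]
\end{proof}

\section{Maximal tractability and resilience}
\label{sec:apps}

When there are few orbits, the Helly property is very restrictive. Call $\Gamma$ \emph{conflict-free} if every instance has an assignment that minimises all of its constraints at once.

\begin{corollary}
\label{cor:slow}
Suppose that the automorphism group of $\Gamma$ is transitive and has $2^{o(n^2)}$ orbits of $n$-tuples. If $\Gamma$ is conflict-free, then $\VCSP(\Gamma)$ is in P. Otherwise it is NP-hard.
\end{corollary}
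\begin{proof}
For a conflict-free language, the optimum is the sum of the minima of the constraints. By Theorem~\ref{thm:main}, it remains to show that the Helly property makes $\Gamma$ conflict-free.

Suppose that some set $S$ has two different atoms, and take $S$ as small as possible. The two atoms have the same proper projections, and $|S|\geq2$ by transitivity. The sorted set $S\times\{1,\dots,n\}$ has $n^{|S|}$ sections over $S$. By Lemma~\ref{lem:glue}, we can choose freely between the two atoms at each of them. This gives at least $2^{n^2}$ orbits of tuples of length $|S|n$, contrary to the assumption.

So each finite set has just one atom. That atom lies in every face, and hence minimises every constraint.
\end{proof}

\subsection{The Interval and Block Algebras}

The Interval Algebra has as its domain the closed rational intervals of positive length. Its $13$ basic relations are the possible orderings of the endpoints of two intervals. They are equality $\equiv$, the relations \emph{precedes} $\mathsf p$, \emph{meets} $\mathsf m$, \emph{overlaps} $\mathsf o$, \emph{during} $\mathsf d$, \emph{starts} $\mathsf s$ and \emph{finishes} $\mathsf f$, and their converses, written $r\conv$. The $k$-dimensional Block Algebra \cite{Balbiani} has $k$-tuples of intervals as elements. A basic relation of it prescribes a basic interval relation in each coordinate.

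The automorphism group of the Block Algebra is transitive. The orbit of an $n$-tuple is determined by $k$ weak orders on $2n$ endpoints, so there are at most $(2n)^{2nk}$ orbits. Thus Corollary~\ref{cor:slow} applies to all first-order definable relations, of any arity, whether or not the basic relations are present. For unions of basic relations, the answer can be listed.

Call a basic relation $r$ \emph{repeatable} if none of its coordinates is $\mathsf m$ or $\mathsf m\conv$. For such $r$, let $\mathcal M_r$ consist of the empty relation and all unions of basic relations that contain $r\cup r\conv$.

\begin{theorem}
\label{thm:block}
Let $\bB$ be a set of unions of basic relations of the $k$-dimensional Block Algebra. If $\bB\subseteq\mathcal M_r$ for some repeatable $r$, then $\MinCSP(\bB)$ is in P. Otherwise it is NP-complete.
\end{theorem}
\begin{proof}
Membership in NP follows by guessing the order of the endpoints. By Corollary~\ref{cor:slow}, it suffices to show that $\bB$ is conflict-free exactly when it lies in some $\mathcal M_r$.

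If $r$ is repeatable, there are arbitrarily long sequences $X_1,\dots,X_n$ with $(X_i,X_j)\in r$ for all $i<j$. If $\bB\subseteq\mathcal M_r$, such a sequence satisfies every constraint that has a non-empty relation and two distinct variables. All other constraints have constant cost. So $\bB$ is conflict-free.

Conversely, let $\bB$ be conflict-free. Apply every non-empty relation of $\bB$ to every ordered pair of distinct variables among $x_1,\dots,x_n$. Some assignment $X_1,\dots,X_n$ satisfies all these constraints. For large $n$, Ramsey's theorem gives $i<j<l$ such that $(X_i,X_j)$, $(X_j,X_l)$ and $(X_i,X_l)$ lie in the same basic relation $r$. This is impossible if a coordinate of $r$ is $\mathsf m$ or $\mathsf m\conv$. So $r$ is repeatable, and $\bB\subseteq\mathcal M_r$.
\end{proof}

The relation $r\cup r\conv$ belongs to $\mathcal M_{r'}$ only if $r'\in\{r,r\conv\}$. Hence, unless P${}={}$NP, there are exactly $(11^k+1)/2$ maximally tractable sets for MinCSP. There are $6$ for the Interval Algebra, given by $r\in\{\equiv,\mathsf p,\mathsf o,\mathsf d,\mathsf s,\mathsf f\}$, and $61$ for the Rectangle Algebra, where $k=2$.

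\subsection{Database queries}

A \emph{bag database} is a finite relational structure whose facts have positive integer multiplicities. The \emph{resilience} of a Boolean query $q$ on it is the least total multiplicity of a set of facts whose removal makes $q$ false. The link between resilience and VCSPs is due to \cite{BSL}, who obtain dichotomies for unions of incidence-acyclic conjunctive queries and for two-way regular path queries. Unions of conjunctive queries over a single binary relation are classified in \cite{BS}. Theorem~\ref{thm:main} covers a class that includes monadic Datalog and unions of conjunctive regular path queries.

\begin{corollary}
\label{cor:mso}
Let $q$ be a Boolean query over a finite relational signature that is preserved by homomorphisms and definable in monadic second-order logic. Computing the resilience of $q$ on bag databases is possible in polynomial time or is NP-hard.
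\end{corollary}
\begin{proof}
Write $\CSP(\bB)$ for the class of finite structures with a homomorphism to $\bB$. By \cite{BKR}, the structures in which such a query is false form a finite union $\CSP(\bB_1)\cup\dots\cup\CSP(\bB_n)$, with every $\bB_i$ $\omega$-categorical. We may assume that $n\geq1$ and that none of these classes contains another. Read a database as an instance whose weights are the multiplicities. Its resilience is then the least of its optima in the problems $\MinCSP(\bB_i)$. If all these problems are in P, we are done.

Otherwise, by Theorem~\ref{thm:main}, one of them is NP-hard, say the first. For each $i>1$, fix a structure in $\CSP(\bB_1)\setminus\CSP(\bB_i)$. Given an instance with $m$ unit-weight constraints, add disjoint copies of these structures, giving their facts multiplicity $m+1$. The optimum over $\bB_1$ is unchanged and at most $m$, whereas every other optimum exceeds $m$. So the resilience equals the optimum over $\bB_1$.
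\end{proof}

\section{Final Remarks}

Finite costs are essential to our argument, since Lemma~\ref{lem:edges} interpolates between functions that expose different atoms. We therefore do not settle the conjecture of \cite{BSL} for languages with infinite costs, a case that contains the Bodirsky--Pinsker conjecture for ordinary CSPs.

Two further questions remain. First, the tables of atoms exist for every $\Gamma$, but we have given no general method to compute them, or to decide the Helly property from a finite description of $\Gamma$. Second, our reductions repeat constraints. It would be interesting to know whether the dichotomy persists when each constraint may occur only once.

\end{document}
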